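\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\lc}{\mathsf c}
\newcommand{\ls}{\mathsf s}
\newcommand{\lm}{\mathsf m}
\newcommand{\be}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\push}{\operatorname{push}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Counterexamples to the semicontinuity of the Aubry set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Aubry set of a $C^\infty$ Tonelli Lagrangian need not depend upper semicontinuously on the Lagrangian, on the potential, or on the cohomology class. We also construct, on every closed manifold of dimension at least $61$, a $C^\infty$ vector field with a chain recurrent point outside the Aubry set of its Ma\~n\'e Lagrangian. This answers a question of A.~Fathi. The examples are skew products over a renormalizable system without periodic orbits. They rely on cohomological equations whose obstructions have polynomial size although the data are smooth.
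\end{abstract}

\maketitle

\section{Introduction}

A basic question about an invariant set defined by a variational principle is whether it can suddenly become larger under a small perturbation. This cannot happen for the Ma\~n\'e set of a Tonelli Lagrangian. For the Aubry set, which carries finer information, the question arose in J.~Mather's work on Arnold diffusion.

Let $L$ be a Tonelli Lagrangian on a closed connected manifold $M$. Its {\it critical value} $c(L)$ is the least constant such that all closed curves have non-negative action for $L+c(L)$. A point belongs to the (projected) {\it Aubry set} $\A(L)$ if it lies on closed curves whose durations tend to infinity and whose actions for $L+c(L)$ tend to zero \cite{Ma93}. For a cohomology class $[\varpi]$ one sets $\A_{[\varpi]}(L)=\A(L-\varpi)$. The following question goes back to Mather \cite[p.~1668]{Ma04}; see also \cite{FFR09}, \cite{Be10}.

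\begin{question}
\label{q:usc}
Is the Aubry set upper semicontinuous on the space of $C^\infty$ Tonelli Lagrangians? That is, if $L_n\to L$ in the $C^\infty$ topology on compact sets, does every limit of points $q_n\in\A(L_n)$ belong to $\A(L)$?
\end{question}

A related question concerns the {\it Ma\~n\'e Lagrangian} of a vector field $X$ on a Riemannian manifold,
$$
L_X(x,v)=\tfrac12\Vert v-X(x)\Vert^2 .
$$
Its critical value is zero, and $\A(L_X)$ contains the periodic orbits of $X$ and consists of chain recurrent points.

\begin{question}[A.~Fathi, see \cite{FFR09}]
\label{q:Fathi}
Is $\A(L_X)$ equal to the chain recurrent set of $X$?
\end{question}

Both questions have positive answers when the quotient Aubry set has zero one-dimensional Hausdorff measure \cite{Be10}, \cite{FFR09}. For smooth Lagrangians this hypothesis holds in dimension at most $3$ \cite{FFR09} (see also \cite{Ma03}), for mechanical Lagrangians at the zero class \cite{So08}, \cite{FFR09}, and generically \cite{BC08}. Geometric criteria are given in \cite{CW24}, and the hypothesis is still assumed in recent work such as \cite{TY26}.

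The examples of Burago, Ivanov and Kleiner \cite{BIK97} and of Mather \cite{Ma04} show that the hypothesis can fail. They build a function of the type discovered by Whitney \cite{Wh35} into the Lagrangian, and so they have only finite smoothness. We prove that the answer to both questions is negative in class $C^\infty$.

\begin{theorem}
\label{thm:main1}
On every closed connected Riemannian manifold $M$ of dimension at least $61$ there exist $C^\infty$ vector fields $X_n\to X$, converging in the $C^\infty$ topology, and periodic points $q_n$ of $X_n$ which converge to a point $q\notin\A(L_X)$.

In particular the Aubry set is not upper semicontinuous at $L_X$, and $q$ is a chain recurrent point of $X$ outside $\A(L_X)$.
\end{theorem}

One may hope that semicontinuity survives for the two restricted kinds of perturbation that are usual in Aubry--Mather theory. It does not.

\begin{theorem}
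\label{thm:main2}
Let $M$ be as above.
\begin{enumerate}
\item There is a $C^\infty$ Tonelli Lagrangian $L$ on $M\times\T^2$ such that the map $c\mapsto\A_c(L)$ on $H^1(M\times\T^2,\R)$ is not upper semicontinuous at $c=0$.
\item There is a $C^\infty$ Tonelli Lagrangian $L$ on $M\times\T^2$ such that the map $U\mapsto\A(L+U)$ on $C^\infty(M\times\T^2)$ is not upper semicontinuous at $U=0$.
\end{enumerate}
\end{theorem}

Our examples resemble the counterexamples of G.~Forni and A.~Kanigowski \cite{FK21} to Khanin's rigidity conjecture. They work with time changes and skew products over renormalizable parabolic flows. Over such a base a cohomological equation with $C^\infty$ data can have a continuous solution of only finite regularity, in contrast with the case of a Diophantine translation. Thus the dynamics can produce the finite regularity which the earlier examples had to put into the data. The counterpart of this phenomenon here is the following statement.

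\begin{theorem}
\label{thm:main3}
For $X$ and $q$ as in Theorem~\ref{thm:main1}, the cohomological inequality
\begin{equation}
\label{eq:HJ}
Xu\le-\tfrac12\Vert du\Vert^2
\end{equation}
has a solution of class $C^{1,1}$ with $d_qu\ne0$, but no such solution of class $C^{\dim M}$.
\end{theorem}

Our skew product depends on a parameter $z\in\R^{18}$, which is a first integral. Its twisted cohomological equation has a bounded solution when $z$ lies on a fractal arc $K$. When $z\notin K$ there is an obstruction, visible at a renormalization time, whose size is at least a fixed power of $\dist(z,K)$. A smooth non-negative potential vanishing on $K$ would be flat there, and could not give such a bound. The arc is so crooked that a power law is enough to make travel along it cost a definite amount of action. On the other hand, arbitrarily small perturbations make this travel free.

The base is not a horocycle flow but a Turing machine, whose renormalization we can prescribe. It is a labelled version of the SMART machine of Cassaigne, Ollinger and Torres-Avil\'es \cite{COT17}, which uses Hooper's recursive method for avoiding periodic orbits \cite{Ho66}. The coding of machines by piecewise affine maps is due to Moore \cite{Mo91}, and the arc is a Koch curve of the kind used by Assouad \cite{As83}. All the properties of these objects that we need are proved below. We have not optimized the dimension, and we do not treat dimensions $4$ to $60$ or the real analytic case.

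\medskip
In \S\ref{sec:base} we describe the base and its renormalization. In \S\ref{sec:skew} we define the arc and the skew product, and we find bounded solutions and periodic orbits. In \S\ref{sec:obstr} we bound the obstruction from below and derive a non-smooth Lyapunov function. In \S\ref{sec:proofs} we pass to smooth flows and prove the theorems.

\section{A renormalizable base}
\label{sec:base}

We define a Turing machine, called the {\it clock}, which prints letters from the set $\mathcal L=\{\lc,\ls,\lm,\bar\lm,\bar\ls,\bar\lc\}$. The letters will stand for contraction, shift, magnification and their inverses.

The states are the letters and one further state $*$. Each state $q$ has a {\it program} $P(q)=(q_1,\dots,q_{\ell(q)})$. For $q\in\{*,\ls,\bar\ls\}$ it is
$$
P(q)=(\lc,\ls,\lm,\bar\lm,\bar\ls,\bar\lc),
$$
and for the other four states it is the same list followed by $q$. The tape symbols are the blank $0$ and the $46$ {\it markers} $[q,i]$, $1\le i\le\ell(q)$.

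The head sits between two cells and faces left or right. We write a configuration as $(q;\alpha,\beta)$, where $\alpha$ and $\beta$ are the infinite words ahead of and behind the head, both read away from it. With $a\in\mathcal L$ and $\mu$ any marker, the rules are
$$
\begin{array}{llll}
(1)&(a;0\alpha,\beta)&\to\ (a_1;\beta,[a,1]\alpha),&\text{print }a_1;\\
(2)&(*;0\alpha,\beta)&\to\ (\lc;\alpha,[*,1]\beta),&\text{print }\lc;\\
(3)&(a;\mu\alpha,\beta)&\to\ (*;\beta,\mu\alpha);&\\
(4)&(*;[q,i]\alpha,\beta)&\to\ (q_{i+1};\beta,[q,i+1]\alpha),&\text{print }q_{i+1}\quad(i<\ell(q));\\
(5)&(*;[a,\ell(a)]\alpha,\beta)&\to\ (a;\alpha,0\beta);&\\
(6)&(*;[*,6]\alpha,\beta)&\to\ (*;\beta,0\alpha).&
\end{array}
$$
In (2) and (5) the head steps over one cell, and in the other rules it turns around. We regard the two halves of the tape as stacks. Each step pops one symbol and then pushes one symbol.

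The renormalization is described by the following words. Let $W_0(a)=a$, let $E_0$ be empty, and set
$$
T_n=\prod_{b\in P(*)}W_n(b)E_n,\qquad W_{n+1}(a)=W_n(a)\prod_{b\in P(a)}W_n(b)E_n,\qquad E_{n+1}=T_nE_n,
$$
with products taken in the order of the program. Throughout the paper, $k=2^n$.

\begin{lemma}
\label{lemma:tests}
The word $T_n$ is obtained from its {\rm skeleton}
$$
\lc^k\,\ls\,\lm^k\,\bar\lm^k\,\bar\ls\,\bar\lc^k
$$
by inserting words $T_i$, $i<n$, after some of the letters.
\end{lemma}

\begin{proof}
We have $W_{n+1}(a)=W_n(a)T_n$ for $a\in\{\ls,\bar\ls\}$, and $W_{n+1}(a)=W_n(a)T_nW_n(a)E_n$ otherwise. By induction, $W_n(a)$ is obtained by such insertions from $a$ in the first case and from $a^k$ in the second. The word $E_n$ is a concatenation of words $T_i$ with $i<n$.
\end{proof}

\begin{lemma}
\label{lemma:cross}
Let $\beta$ begin with a marker and let $\alpha$ be arbitrary.
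\begin{enumerate}
\item[(a)] From $(a;0^n\alpha,\beta)$ the clock reaches $(a;\alpha,0^n\beta)$, and prints $W_n(a)$ without its first letter.
\item[(b)] From $(*;0^n\beta,\alpha)$ it reaches $(*;\beta,0^n\alpha)$, and prints $E_n$.
\item[(c)] From $(\ls;0\alpha,0^n\beta)$ it reaches $(\ls;\alpha,0^{n+1}\beta)$, and prints $T_n$. The last step is rule (5) applied to the marker $[\ls,6]$.
\end{enumerate}
In all cases the head ends facing its initial direction. In (a) and (b) it stays within the block of $n$ cells, and fewer than $16^n$ steps are used.
\end{lemma}

\begin{proof}
For $n=0$, (a) and (b) are trivial. Assume them for $n$. Then (a), rule (3) and (b) give a {\it round} of width $n$:
$$
(b;0^n\beta,\mu\alpha)\ \longrightarrow\ (b;\beta,0^n\mu\alpha)\ \longrightarrow\ (*;0^n\mu\alpha,\beta)\ \longrightarrow\ (*;\mu\alpha,0^n\beta).
$$
A round reverses the direction. Together with the step which starts it and prints $b$, it prints $W_n(b)E_n$.

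From $(a;0^{n+1}\alpha,\beta)$ the clock first reaches $(a;0\alpha,0^n\beta)$. Rule (1), and then rule (4), start one round for each entry of $P(a)$. This leads to $(*;[a,\ell(a)]\alpha,0^n\beta)$, and rule (5) gives $(a;\alpha,0^{n+1}\beta)$. This proves (c), and (a) for $n+1$.

From $(*;0^{n+1}\beta,\alpha)$, rules (2) and (4) start six rounds, which lead to $(*;[*,6]\alpha,0^n\beta)$. Rule (6) gives $(*;0^n\beta,0\alpha)$, and (b) for $n$ finishes the crossing.

If $t_n$ bounds the number of steps, we may take $t_{n+1}=t_n+7(2t_n+2)+1$. Hence $t_n\le16^n-1$.
\end{proof}

The next lemma applies to every configuration, whatever is written on the tape.

\begin{lemma}
\label{lemma:every}
There is an integer $C_*$ such that, for every $n\ge1$ and every initial configuration, the clock prints a complete copy of $T_n$ within $N_n:=C_*16^n$ steps. Until that copy is finished, the head stays within distance $C_*n^2$ of its initial position.
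\end{lemma}

\begin{proof}
Call a configuration {\it ready} if it has the form $(a;0^{n+1}\alpha,\beta)$ with $\beta$ beginning with a marker. By Lemma~\ref{lemma:cross}(a), the clock then prints $T_n$ within $16^{n+1}$ steps, moving by at most $n+1$ cells. Call a configuration an {\it arrival of width $j\le\infty$} if its state is $*$, the first symbol ahead is a marker, and the word behind begins with exactly $j$ blanks.

Within two steps, any configuration becomes an arrival, or has its state in $\mathcal L$ and a marker immediately behind the head. In the second case it is ready, or a round of width at most $n$ leads to an arrival.

Consider an arrival $(*;[q,i]\alpha,0^j\beta)$ of width $j\le n+1$. After at most six rounds we have $i=\ell(q)$. If $q=*$, rule (6) and Lemma~\ref{lemma:cross}(b) lead to $(*;\beta,0^{j+1}\alpha)$. If $q\in\mathcal L$, rule (5) gives $(q;\alpha,0^{j+1}\beta)$. It is followed by rule (3) and Lemma~\ref{lemma:cross}(b), or by rule (1) and a round. In every case we obtain an arrival of larger width, in $O(16^j)$ steps and within distance $j+1$.

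Finally, an arrival of width at least $n+2$ becomes ready after one of the sequences of rules (4); (6),(2); (5),(1); (5),(3),(2). Summing over the widths gives both bounds.
\end{proof}

In particular the clock has no periodic orbit. Indeed, along $T_n$ the number of letters $\lc$ minus the number of letters $\bar\lc$ rises by $2^n$ and returns to zero, and in a periodic word this cannot happen for all $n$.

\section{Skew products and bounded solutions}
\label{sec:skew}

From now on $\R^\nu$ carries the maximum norm, and $\be_i$ are the basis vectors. We fix $B=10^{18}$.

\subsection{A Whitney arc}

\begin{lemma}
\label{lemma:arc}
There exist an integer $D\ge B^{17}$, distinct points $v_0,\dots,v_{D-1}\in\Z^{18}$ of norm at most $B$, signed permutation matrices $O_d$, and a continuous curve $\gamma:[0,1]\to[-1,1]^{18}$ from $0$ to $\be_1$, with the following properties. If $S_d(x)=(v_d+O_dx)/B$, then
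$$
\gamma\Big(\frac{d+t}D\Big)=S_d\gamma(t)\quad(0\le d<D),\qquad |t-t'|\le C\,|\gamma(t)-\gamma(t')|^{17}.
$$
\end{lemma}

\begin{proof}
Let $b=B/10$. We define a self-avoiding lattice path $v_0=0,\dots,v_D=B\be_1$ with unit steps. It follows the first axis up to $4b\be_1$. Then it visits all points of the slices $\{j\}\times\{0,\dots,b\}^{17}$, $4b\le j<6b$, following a fixed Hamiltonian path of the grid alternately forwards and backwards. The number of slices is even, so it comes back to the axis, which it follows to the end. We have $D\ge b^{18}=B^{17}$. Choose $O_d$ with $O_d\be_1=v_{d+1}-v_d$.

Let $\Delta=\{x:|x_i|\le\frac12\min(x_1,1-x_1)\text{ for }i\ge2\}$ and $\Delta_d=v_d+O_d\Delta$. The set $\Delta_d$ lies within $1/4$ of the $d$-th edge. We have $\Delta_d\subset B\Delta$: this is immediate for edges on the axis, and for the others it follows from $b+1\le\frac12(4b-1)$. So $S_d\Delta\subset\Delta$, and the contraction principle gives a curve $\gamma$ in $\Delta$, from $0$ to $\be_1$, which satisfies the functional equation.

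Non-consecutive edges are at distance at least $1$, so the corresponding sets $\Delta_d$ are at distance at least $1/2$. For consecutive edges with common vertex $v$, and points $x,x'$ in the corresponding sets, we have
\begin{equation}
\label{eq:cone}
|x-x'|\ge\tfrac12\max(|x-v|,|x'-v|).
\end{equation}
To see this, suppose $|x-v|\ge|x'-v|$, and take components in the direction of the edge of $x$, oriented away from $v$. The component of $x-v$ is $|x-v|$, and that of $x'-v$ is at most $\frac12|x'-v|$.

We have $|\gamma(t)|\ge1/(2B)$ for $t\ge1/D$. By self-similarity and $D\ge B^{17}$, this gives $t\le(2B|\gamma(t)|)^{17}$ for all $t$. The same argument applies at the other endpoint.

Now let $t\ne t'$. If both lie in one interval $[d/D,(d+1)/D]$, replace them by $Dt-d$ and $Dt'-d$. This multiplies the left side of the required inequality by $D$, and the right side by $B^{17}\le D$, so it suffices to treat the new pair. After finitely many replacements the points lie in different intervals. If these are not consecutive, then $|\gamma(t)-\gamma(t')|\ge1/(2B)$. If they are, we use \eqref{eq:cone} and the estimates at the endpoints.
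\end{proof}

Let $K=\gamma([0,1])$. For $z\in\R^{18}$ choose a nearest point $\gamma(t)$ of $K$ and set $w(z)=t$. Then $w(0)=0$ and $w(\be_1)=1$, and there is a constant $C_0$ such that
\begin{equation}
\label{eq:w}
|w(z)-w(z')|\le C_0\big(\dist(z,K)+|z-z'|\big)^{17}\quad\text{for all }z,z'.
\end{equation}

\subsection{The skew product}

We encode stacks by real numbers. Let $Q=200$, and give the $47$ tape symbols distinct codes $\kappa(s)\in\{0,4,\dots,184\}$, with $\kappa(0)=0$. For a tape symbol $s$ and a {\it digit} $d\in\{0,\dots,D-1\}$, set
$$
\push_s(\lambda)=\frac{\lambda+\kappa(s)}Q\quad(\lambda\in\R),\qquad\push_d(y)=\frac{y+4v_d}{B^2}\quad(y\in\R^{18}).
$$
In each of the two families, the images of the unit ball lie in the unit ball and are at mutual distance at least $2/B^2$. We call them the {\it boxes} of the symbols. To pop a symbol is to apply the inverse map.

The phase space is $\R^{57}$, with coordinates
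$$
u=(z,x,y,\lambda,\rho,\sigma)\in\R^{18}\times\R^{18}\times\R^{18}\times\R\times\R\times\R .
$$
Here $\lambda$ and $\rho$ are the left and right halves of the tape, and $\sigma$ is an integer code for the state and direction of the clock.

A {\it branch} $i$ is specified by a state, a direction, the symbol ahead of the head and, if the corresponding rule prints $\lm$ or $\bar\lm$, a digit $d$. It defines an invertible affine map $A_i$. This map fixes $z$, performs the pop and the push of the rule on $(\lambda,\rho)$, and translates $\sigma$ to the new code. It acts on $(x,y)$ according to the printed letter:
$$
\begin{array}{llll}
\lc:&x\mapsto B^{-2}x,&\bar\lc:&x\mapsto B^2x,\\
\ls:&x\mapsto x+z,&\bar\ls:&x\mapsto x-z,\\
\lm:&(x,y)\mapsto(S_d^{-1}x,\push_dy),\qquad&\bar\lm:&(x,y)\mapsto(S_dx,\push_d^{-1}y).
\end{array}
$$
If no letter is printed, $(x,y)$ is fixed. The {\it domain} $P_i$ is the compact convex set defined by the following conditions: $|z|,|y|,|\lambda|,|\rho|\le1$; $|x|\le2$; $\sigma$ is the code of the branch; and every stack which is popped lies in the box of the popped symbol.

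Let $i_*$ be the branch of rule (5) which reads $[\ls,6]$ facing right. We add $36$ {\it copies} of $i_*$, with the same map and domain, indexed by $v\in\{\pm\be_1,\dots,\pm\be_{18}\}$. All branches defined so far are called {\it ordinary}. The last branch is the {\it return branch} $r$. Its domain is $P_r=P_{i_*}\cap\{z=\be_1\}$, and its map is $A_{i_*}$ followed by $z\mapsto z-\be_1$.

A {\it run} is a sequence of points $u_j\in P_{i_j}$ with $u_{j+1}=A_{i_j}u_j$. Along a run of ordinary branches, $x_j$ is a bounded solution of a twisted cohomological equation over the clock, whose right-hand side depends on $z$.

For $I=(I_1,I_2)\in\R^2$ we define the {\it $I$-perturbed system} by two changes. The map of the copy with index $v$ is followed by the translation $(z,\lambda)\mapsto(z+I_1v,\lambda+I_2)$. The map of the return branch is followed by $\lambda\mapsto\lambda+I_2$.

\subsection{Bounded solutions and periodic runs}

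\begin{lemma}
\label{lemma:bounded}
Let $z\in K$. One can assign digits to the letters $\lm,\bar\lm$ of $T_n$ so that the following holds. Starting from any $(x,y)$ with $|x|\le2$ and $|y|\le1$, the conditions on $(x,y)$ in the definition of the domains are satisfied throughout $T_n$, and $(x,y)$ returns to its initial value.
\end{lemma}

\begin{proof}
Choose digits $d_1,d_2,\dots$ with $S_{d_j}^{-1}\cdots S_{d_1}^{-1}z\in K$ for all $j$. In the skeleton, assign $d_1,\dots,d_k$ to the letters $\lm$ and $d_k,\dots,d_1$ to the letters $\bar\lm$. The second half of the skeleton then undoes the first, and the conditions on $y$ hold. The values taken by $x$ are $B^{-2j}x$ and
$$
S_{d_j}^{-1}\cdots S_{d_1}^{-1}(z+B^{-2k}x),\qquad0\le j\le k.
$$
The latter have norm at most $1+2B^{j-2k}\le2$. By Lemma~\ref{lemma:tests} and induction on $n$, the inserted words respect the conditions and do not change $(x,y)$.
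\end{proof}

\begin{lemma}
\label{lemma:periodic}
There is a sequence $I^{(n)}\to0$ such that the $I^{(n)}$-perturbed system has a periodic run which uses the return branch.
\end{lemma}

\begin{proof}
Fix a marker $\mu$. The word $0^n\mu0^\infty$ is encoded by $\lambda_n=\kappa(\mu)Q^{-n-1}$. Set
$$
I^{(n)}=(B^{-k},\ \lambda_n-\lambda_{n+1}),\qquad z_j=\gamma(j/D^k)\quad(0\le j\le D^k).
$$
By self-similarity, $z_{j+1}-z_j=B^{-k}v$ for some $v=\pm\be_l$.

Let $u^{(j)}$ be the point with $z=z_j$, $x=y=0$, $\lambda=\lambda_n$, $\rho=0$, in the state $\ls$ facing right. By Lemmas~\ref{lemma:cross}(c) and~\ref{lemma:bounded}, there is a run from $u^{(j)}$ which prints $T_n$ and ends with the branch $i_*$. Its endpoint differs from $u^{(j)}$ only in that $\lambda=\lambda_{n+1}$.

For $j<D^k$, replace the last branch by the perturbed copy with index $v=B^k(z_{j+1}-z_j)$. The run then ends at $u^{(j+1)}$. For $j=D^k$ we have $z_j=\be_1$. Replace the last branch by the perturbed return branch, so that the run ends at $u^{(0)}$. The concatenation of these runs is periodic.
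\end{proof}

\section{Obstructions and a non-smooth Lyapunov function}
\label{sec:obstr}

In this section we study the unperturbed system. Let $p$ be the number of branches, and fix $\theta>0$ with
\begin{equation}
\label{eq:theta}
4\theta<B^{-2},\qquad\theta<\frac1{8p+8},\qquad C_0(3\theta)^{17}\le\frac16 .
\end{equation}

\begin{definition}
A {\rm pseudo-run} of length $J$ consists of points $u_0,\dots,u_J$ and branches $i_0,\dots,i_J$ with $\dist(u_j,P_{i_j})\le\theta$. Its {\rm errors} are $\varepsilon_j=|u_{j+1}-A_{i_j}u_j|$, $0\le j<J$, and its {\rm energy} is $\E=\sum\varepsilon_j^2$. It is {\rm ordinary} if $i_0,\dots,i_{J-1}$ are ordinary.
\end{definition}

\subsection{The size of the obstruction}

Set $\delta_n=\theta B^{-4k}/(N_n+1)$.

\begin{lemma}
\label{lemma:obstruction}
There is $n_0$ such that for $n\ge n_0$ every ordinary pseudo-run of length $N_n$ with $\sum\varepsilon_j\le\delta_n$ satisfies
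$$
\dist(z_0,K)\le5B^{-k}.
$$
\end{lemma}

\begin{proof}
We first make an observation about a stack with contraction ratio $1/\Lambda$, where $\Lambda$ is $Q$ or $B^2$. Suppose that $s$ is pushed, and that the matching pop uses the symbol $s'$. Suppose that all matched pairs in between have equal symbols, and that in between the height exceeds its value after the push by at most $R$. Then
\begin{equation}
\label{eq:stack}
\Lambda^R\delta_n\le\theta\quad\Longrightarrow\quad s=s'.
\end{equation}
Indeed, the exact result of the push lies within $\theta$ of the box of $s$. The intermediate operations compose to the identity, and they amplify each error by at most $\Lambda^R$. So the value before the pop lies within $2\theta$ of the box of $s$. It also lies within $\theta$ of the box of $s'$, and distinct boxes are more than $3\theta$ apart.

\smallskip
{\it The clock works correctly.} Since $3\theta<1$, the state and direction of $i_{j+1}$ are those produced by $i_j$. Up to the first tape pop that disagrees with its matching push, the branches therefore describe a true evolution of the clock, whose initial tape is defined by the unmatched pops. By Lemma~\ref{lemma:every}, until this evolution has printed $T_n$ the heights of the tape stacks vary by at most $2C_*n^2+2$. For large $n$ we have $Q^{2C_*n^2+2}\delta_n\le\theta$, so by \eqref{eq:stack} no disagreement occurs before that time. Hence a segment of the pseudo-run prints $T_n$.

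\smallskip
{\it The digits are remembered.} By Lemma~\ref{lemma:tests}, the letters $\lm$ and $\bar\lm$ of $T_n$ are matched like brackets, within each skeleton. The digit stack rises by at most $k+k/2+\dots+1<2k$. Since $B^{4k}\delta_n\le\theta$, induction on the time of the pop and \eqref{eq:stack} show that matched digits are equal. Consequently, for fixed $z$, the affine maps of each inserted word $T_i$ compose to the identity on $x$.

\smallskip
{\it The equation for $x$.} Let $x'$ be the value of $x$ at the beginning of $T_n$, so that $|x'|\le3$. Compare the pseudo-run with the exact evolution of $x'$ under the same branches, with $z$ frozen at $z_0$. Since $|z_j-z_0|\le\delta_n$, the sum of the one-step discrepancies in $x$ is at most $(N_n+1)\delta_n$.

Each prefix of $T_n$ acts on $x$ with linear part $B^h$ times an isometry, where $-4k<h\le0$. This follows by induction from Lemma~\ref{lemma:tests}, since $-2k\le h\le0$ on the skeleton. So each discrepancy is amplified by at most $B^{4k}$, and the two evolutions differ by at most $\theta$.

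Let $d_1,\dots,d_k$ be the digits of the letters $\lm$ of the skeleton. After the last of them the exact value is
$$
x^*=S_{d_k}^{-1}\cdots S_{d_1}^{-1}(z_0+B^{-2k}x'),
$$
and $|x^*|\le2+2\theta\le4$. Thus $z_0+B^{-2k}x'$ is within $4B^{-k}$ of the point $S_{d_1}\cdots S_{d_k}(0)\in K$. The lemma follows.
\end{proof}

\subsection{The cost of moving along the arc}

Below, $c$ denotes positive constants independent of the pseudo-run.

\begin{lemma}
\label{lemma:Lyapunov}
There is $C_1$ such that every ordinary pseudo-run satisfies
$$
|w(z_J)-w(z_0)|\le C_1\E+C_0\big(3\dist(z_J,K)\big)^{17}.
$$
\end{lemma}

\begin{proof}
Given an index $j$, let $R=\dist(z_j,K)$. Let $j'>j$ be the first index, if there is one, such that $S:=|z_{j'}-z_j|\ge R/2$. Both $R$ and $S$ are at most $3$. We claim that
\begin{equation}
\label{eq:claim}
\sum_{j\le l<j'}\varepsilon_l^2\ge c\,S^{17}.
\end{equation}
Ordinary branches fix $z$, so $|z_{l+1}-z_l|\le\varepsilon_l$. If $S\ge R$, then $\varepsilon_{j'-1}\ge S-R/2\ge S/2$, and \eqref{eq:claim} follows.

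If $S<R$, let $n\ge n_0$ be minimal with $5B^{-k}<R$. Then $B^{-k}\ge cR^2$. The first $\min(j'-j,N_n)$ errors after time $j$ have sum at least $\delta_n$. When $j'-j\le N_n$ this holds because the sum is at least $R/2$, and otherwise it follows from Lemma~\ref{lemma:obstruction}. Since $N_n=C_*k^4$, the Cauchy--Schwarz inequality gives
$$
\sum_{j\le l<j'}\varepsilon_l^2\ge\frac{\delta_n^2}{N_n}\ge c\,B^{-8k}k^{-12}\ge c\,B^{-17k/2}\ge c\,R^{17}.
$$
This proves \eqref{eq:claim}.

By \eqref{eq:w} we have $|w(z_{j'})-w(z_j)|\le C_0(3S)^{17}$. So the change of $w$ between $j$ and $j'$ is at most a constant times the energy between these times. Start from $j=0$ and iterate $j\mapsto j'$. At the last index $j$, either $j=J$ or $|z_J-z_j|<R/2$. In the second case $R\le2\dist(z_J,K)$, and \eqref{eq:w} bounds $|w(z_J)-w(z_j)|$ by the last term in the statement.
\end{proof}

\begin{lemma}
\label{lemma:cycle}
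There is $c_1>0$ such that every pseudo-run of length $J\ge1$ with $i_0=i_J=r$ has energy at least $c_1$.
\end{lemma}

\begin{proof}
We may assume that $i_1,\dots,i_{J-1}$ are ordinary and that $\varepsilon_0\le\theta$. Then $|z_1|\le2\theta$ and $|z_J-\be_1|\le\theta$. By \eqref{eq:w} and \eqref{eq:theta}, $w(z_1)\le1/6$ and $w(z_J)\ge5/6$. Lemma~\ref{lemma:Lyapunov}, applied from time $1$ to time $J$, gives $2/3\le C_1\E+1/6$.
\end{proof}

\section{Main results}
\label{sec:proofs}

\subsection{Vector fields}

The following is a more precise form of Theorem~\ref{thm:main1}.

\begin{theorem}
\label{thm:precise}
Let $M$ be a closed connected Riemannian manifold of dimension $N\ge61$. There exist $C^\infty$ vector fields $X,Z_1,Z_2$ and a compact set $\mathcal Q\subset M$ with the following properties, where $X_I=X+I_1Z_1+I_2Z_2$.
\begin{enumerate}
\item[(a)] For all large $n$, the field $X_{I^{(n)}}$ has a periodic orbit which meets $\mathcal Q$.
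\item[(b)] The $L_X$-action of closed curves of duration at least $1$ through points of $\mathcal Q$ is bounded below by a positive constant. In particular $\mathcal Q\cap\A(L_X)=\emptyset$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\it Step 1: a diffeomorphism.} We add one coordinate $\xi$ which selects the branch and one coordinate $\eta$ which records it. Number the branches from $1$ to $p$ and let $\Lambda=4p+4$. On $\R^{N-2}=\R^{57}\times\R\times\R\times\R^{N-61}$, with points $\hat u=(u,\xi,\eta,u')$, define
$$
\hat A_i\hat u=\Big(A_iu,\ \Lambda\xi-4i,\ \frac{\pm\eta+4i}\Lambda,\ u'\Big),
$$
$$
\hat P_i=P_i\times\Big[\frac{4i-1}\Lambda,\frac{4i+1}\Lambda\Big]\times[-1,1]\times\{0\}.
$$
The sign is chosen so that $\hat A_i$ preserves orientation. Let $\hat P=\bigcup\hat P_i$, and let $U_i$ be the closed $\theta$-neighbourhood of $\hat P_i$. By \eqref{eq:theta}, the convex bodies $U_i$ are disjoint, as one sees from $\xi$. Their images $\hat A_iU_i$ are disjoint, as one sees from $\eta$.

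By the disc theorem \cite[Ch.~8, \S3]{Hi76}, two families of $p$ disjoint orientation-preserving embeddings of closed balls in $\R^{N-2}$ differ by a compactly supported isotopy. Hence there is a compactly supported time-dependent vector field $Y_\tau$, vanishing for $\tau\notin(1/4,1/2)$, whose time-one map $F$ equals $\hat A_i$ on $U_i$ for every $i$. We regard $\tau$ as a point of $\T=\R/\Z$.

\smallskip
{\it Step 2: the vector fields.} Let $\Omega'\subset\Omega$ be concentric closed Euclidean balls of different radii, such that the interior of $\Omega'$ contains the supports of the $Y_\tau$ and all the sets $U_i$, $\hat A_iU_i$. Choose the following smooth objects:
\begin{itemize}
\item a vector field $G$ on $\Omega$ which vanishes on $\Omega'$ and points strictly inwards on $\partial\Omega$;
\item a function $V\ge0$ on $\T\times\Omega$ which vanishes if $|\tau|\ge1/4$ or $\hat u\in\hat P$, and is at least $1$ if $|\tau|\le1/8$ and $\dist(\hat u,\hat P)\ge\theta/2$;
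\item a function $\varphi$ on $[-1,1]$ with $\varphi(0)=0$, $\varphi>0$ on $[-1,1/2]\setminus\{0\}$, and $\varphi(1)<0$;
\item a function $\chi\ge0$ on $[-1,1]$, equal to $1$ on $[-1,1/2]$ and to $0$ near $1$.
\end{itemize}
The region $\mathcal R=\T\times\Omega\times[-1,1]$ is a thickened circle, so we can embed it in $M$. In its coordinates $(\tau,\hat u,\zeta)$, define $X$ by
$$
\dot\tau=1,\qquad\dot{\hat u}=Y_\tau(\hat u)+G(\hat u),\qquad\dot\zeta=\chi(\zeta)V(\tau,\hat u)+\varphi(\zeta),
$$
and extend it smoothly to $M$. It points strictly inwards on every face of $\partial\mathcal R$. Set $\mathcal Q=\{0\}\times\hat P_r\times\{0\}$.

In the perturbed system, each $A_i$ is followed by a translation by a vector $I_1V_{i,1}+I_2V_{i,2}$. Let $\psi$ be a bump function of integral $1$ supported in $(1/2,3/4)$. For $l=1,2$, let $Z_l$ be a smooth vector field, supported in the part of $\mathcal R$ where $\tau\in(1/2,3/4)$, which equals $\psi(\tau)V_{i,l}$ on $\T\times\hat A_iU_i\times\{0\}$ for every $i$.

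\smallskip
{\it Step 3: proof of (a).} The periodic run of Lemma~\ref{lemma:periodic} lifts to a periodic sequence $\hat u_j\in\hat P_{i_j}$. Indeed, take $\xi_j=\sum_{l\ge0}4i_{j+l}\Lambda^{-l-1}$, let $\eta_j$ be the periodic solution of its contracting recursion, and take $u'=0$.

Consider the orbit of $(0,\hat u_j,0)$ under $X_{I^{(n)}}$. The coordinate $\hat u$ reaches $\hat A_{i_j}\hat u_j$ at $\tau=1/2$. For large $n$ it is then translated, inside $\hat A_{i_j}U_{i_j}$, to $\hat u_{j+1}$, which it reaches at $\tau=3/4$. It lies in $\hat P$ whenever $|\tau|\le1/4$. Hence $V=0$ along the orbit, and $\zeta$ remains $0$. We obtain a periodic orbit, which meets $\mathcal Q$ because the run uses the return branch.

\smallskip
{\it Step 4: proof of (b).} Let $\Gamma:[0,T]\to M$, $T\ge1$, be a closed curve with $\Gamma(0)\in\mathcal Q$ and with action $a$. We show that $a$ cannot be arbitrarily small. Constants $C$ are independent of $\Gamma$.

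If $f$ is a smooth function, then wherever $Xf\ge c>0$ we have
$$
-df(\dot\Gamma)\le C\Vert\dot\Gamma-X\Vert-c\le\frac{C^2}{4c}\Vert\dot\Gamma-X\Vert^2 .
$$
So it costs a definite amount of action to cross a layer against a transverse drift. Applied to collars of the faces of $\mathcal R$, this shows that $\Gamma$ stays in $\mathcal R$ when $a$ is small. Apply it also to $f=\zeta$ on the two layers $1/200\le|\zeta|\le1/100$. Since $\Gamma$ begins and ends at $\zeta=0$, we get $|\zeta|\le1/100$ along $\Gamma$ when $a$ is small.

Lift $\tau$ to $\R$ with $\tau(0)=0$. On a time interval of length $t$, the increment of $\tau$ differs from $t$ by at most $C\sqrt{at}$. Hence $J=\tau(T)$ is a positive integer. Let $t_j$ be the first time at which $\tau=j$ for $0\le j<J$, and let $t_J=T$. Then $1/2\le t_{j+1}-t_j\le2$. Write $\hat u_j$ for the $\hat u$-coordinate of $\Gamma(t_j)$, and $a_j$ for the action on $[t_j,t_{j+1}]$. By Gronwall's inequality, on this interval $\Gamma$ stays within $C\sqrt{a_j}$ of the orbit of $\Gamma(t_j)$. Also $|t_{j+1}-t_j-1|\le C\sqrt{a_j}$.

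We claim that $\dist(\hat u_j,\hat P)\le\theta$ for all $j$. Suppose not, for some $j<J$. For a time $1/10$, the $\hat u$-coordinate of the orbit of $\Gamma(t_j)$ is then either constant or outside $\Omega'$, so it stays at distance more than $\theta$ from $\hat P$. For small $a$ it follows that $V\ge1$ along $\Gamma$ on $[t_j,t_j+1/10]$. Then $\zeta$ increases by at least $1/10-C\sqrt a$, which contradicts $|\zeta|\le1/100$. The claim also holds for $j=J$, since $\hat u_J=\hat u_0$.

Thus $\hat u_j\in U_{i_j}$ for a unique branch $i_j$, and
$$
|\hat u_{j+1}-\hat A_{i_j}\hat u_j|=|\hat u_{j+1}-F(\hat u_j)|\le C\sqrt{a_j}.
$$
The $u$-coordinates form a pseudo-run with $i_0=i_J=r$ and energy at most $Ca$. Lemma~\ref{lemma:cycle} gives $a\ge c_1/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $X_n=X_{I^{(n)}}$, and let $q_n\in\mathcal Q$ be a periodic point of $X_n$. After passing to a subsequence, $q_n\to q\in\mathcal Q$, and $q\notin\A(L_X)$. On the other hand $q_n\in\A(L_{X_n})$, and $L_{X_n}\to L_X$.

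Cut the periodic orbit of $q_n$ into pieces of duration between $1$ and $2$. Given $\varepsilon>0$, for large $n$ this yields a closed $\varepsilon$-chain of $X$ through $q$. So $q$ is chain recurrent.
\end{proof}

\subsection{Cohomology classes and potentials}

We turn the parameter $I$ first into a momentum and then into a position. Let $\omega$ denote the coordinate on $\T^2$, and let $q_n\to q$ be as above.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
(1) On $T^*(M\times\T^2)$, with momenta $(P,I)$, consider
$$
H=\tfrac12\Vert P\Vert^2+P(X_I)+\tfrac b2(I_1^2+I_2^2).
$$
Since $X_I$ is affine in $I$, this is a quadratic polynomial in the momenta. It is strictly convex for large $b$. Let $L$ be its Legendre transform. For fixed $I$ set
$$
L^I=L-I\cdot\dot\omega+\tfrac b2(I_1^2+I_2^2).
$$
Fenchel's inequality, optimized over $P$, gives $L^I\ge\frac12\Vert v-X_I\Vert^2$. Moreover $L^I$ is quadratic in the velocity and vanishes at $(v,\dot\omega)=(X_I,bI)$. So $L^I$ has critical value zero, and its Aubry set is $\A_{[I\cdot d\omega]}(L)$.

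For $I=0$ the inequality shows that $\A_0(L)\subset\A(L_X)\times\T^2$. For $I=I^{(n)}$, follow the periodic orbit of $q_n$ for a large multiple $T$ of its period. Let $\omega$ move from $0$ with a constant velocity $bI+O(1/T)$, chosen so that the curve closes. The $L^I$-action is $O(1/T)$. Hence $(q_n,0)\in\A_{[I^{(n)}\cdot d\omega]}(L)$, while $(q,0)\notin\A_0(L)$.

(2) Let $I(\omega)=(\sin2\pi\omega_1,\sin2\pi\omega_2)$ and $\Phi(\omega)=\sin^2\pi\omega_1+\sin^2\pi\omega_2$. Define
$$
L=\tfrac12\Vert v-X_{I(\omega)}\Vert^2+\tfrac12(\dot\omega_1^2+\dot\omega_2^2)+\Phi(\omega).
$$
Its critical value is zero. Since $|I(\omega)|^2\le4\Phi(\omega)$, we have $L\ge cL_X$ for some $c>0$. Hence $\A(L)\subset\A(L_X)\times\T^2$.

Choose $\omega^{(n)}\to0$ with $I(\omega^{(n)})=I^{(n)}$, and let $U_n(\omega)=\Phi(\omega-\omega^{(n)})-\Phi(\omega)$. Then $U_n\to0$ in $C^\infty$. The Lagrangian $L+U_n$ is non-negative, and it vanishes along the periodic orbit of $q_n$ placed at $\omega=\omega^{(n)}$. So $(q_n,\omega^{(n)})\in\A(L+U_n)$, while $(q,0)\notin\A(L)$.
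\end{proof}

\subsection{Regularity of subsolutions}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
The solutions of \eqref{eq:HJ} are the critical subsolutions of the Hamiltonian $\frac12\Vert P\Vert^2+P(X)$, which is dual to $L_X$. By a theorem of Bernard \cite{Be07}, every Tonelli Hamiltonian on a closed manifold has a $C^{1,1}$ critical subsolution which is strict outside the Aubry set. Since $q\notin\A(L_X)$, this subsolution has $d_qu\ne0$.

Suppose that a solution $u$ of class $C^{\dim M}$ has $d_qu\ne0$, and let $\phi_t$ be the flow of $X$. Then $u(\phi_1q)<u(q)$. By Sard's theorem there is a regular value $u_0$ strictly between these two numbers. By \eqref{eq:HJ}, $Xu<0$ on $\{u=u_0\}$. Thus $\{u\le u_0\}$ is a trapping region whose interior contains $\phi_1q$, and which does not contain $q$. This is impossible, because $q$ is chain recurrent.
\end{proof}

\end{document}
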